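\documentclass[12pt,twoside]{amsart}
\usepackage{amssymb,amsmath}

\title{Two-sided slope inequalities in arbitrary dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\pr}{\mathbb{P}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\sO}{\mathcal{O}}
\newcommand{\sE}{\mathcal{E}}
\newcommand{\sG}{\mathcal{G}}
\newcommand{\sJ}{\mathcal{J}}
\newcommand{\sM}{\mathcal{M}}
\newcommand{\sQ}{\mathcal{Q}}
\newcommand{\sZ}{\mathcal{Z}}
\newcommand{\Supp}{\operatorname{Supp}}
\newcommand{\mult}{\operatorname{mult}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\val}{\operatorname{val}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\CM}{\mathrm{CM}}

\newtheorem{thm}{Theorem}[section]
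\newtheorem{lemma}[thm]{Lemma}
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{corollary}[thm]{Corollary}
\newtheorem{claim}[thm]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\newtheorem*{nott}{Notation and terminology}
\numberwithin{equation}{section}

\begin{document}

\maketitle

\begin{abstract}
The $m$-th slope of a fibration $f\colon X\to B$ over a curve, with
$n$-dimensional fibers of general type, is the ratio of the relative canonical
volume to $\deg f_*\omega_{X/B}^{\otimes m}$. We bound it from above by a constant
depending only on $n$, for every $m\geqslant 2$ such that the direct image is
nonzero. We also prove upper and lower slope inequalities for all stable families
that are asymptotically sharp in $m$, uniformly in the volume and in the Cartier
index of the fibers.
\end{abstract}

\setcounter{tocdepth}{1}
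\tableofcontents

\section{Introduction}\label{intro_section}

Let $f\colon X\to B$ be a morphism from a smooth projective variety onto a smooth
curve, whose general fiber $F$ is an $n$-fold of general type. Its basic numerical
invariants are the top self-intersection number $K_f^{n+1}$ of the relative
canonical divisor on the relative canonical model, and the degrees of the bundles
\[
\sE_m:=f_*\omega_{X/B}^{\otimes m}.
\]
A \emph{slope inequality} compares them. For stable families these numbers are the
degrees of the classes $\lambda_{\CM}$ and $\lambda_m$ on the moduli space, so
slope inequalities also describe nef divisors on that space.

For $n=1$, with fibers of genus $g$, one has
\[
\frac{4(g-1)}{g}\deg\sE_1\leqslant K_f^2\leqslant 12\deg\sE_1.
\]
The left inequality is due to Xiao \cite{X} and Cornalba--Harris \cite{CH}. The
right one comes from Noether's formula. Both constants stay in a fixed interval
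as $g$ grows.

The left inequality has been extended to higher dimensions by Ohno \cite{O},
Barja--Stoppino \cite{BS} and others. Codogni, Tasin and Viviani \cite{CTV} proved
it for all stable families, with a constant depending only on $n$. They also
obtained inequalities $m^{n+1}K_f^{n+1}\geqslant s\deg\sE_m$, where $s<2$ for
general stable families \cite[Theorem B]{CTV}; see also \cite[\S 11]{CPT}. For a
fixed non-isotrivial family the ratio $m^{n+1}K_f^{n+1}/\deg\sE_m$ tends to
$(n+1)!$.

Less is known about the right inequality. The theorems of Viehweg \cite{V},
Koll\'ar \cite{K90} and Fujino \cite{F18} give the positivity of $\deg\sE_m$ for
suitable $m$. Codogni, Patakfalvi and Tasin \cite{CPT} made such positivity
effective for families with klt general fiber. On a single moduli space, the
ampleness of $\lambda_m$ for divisible $m$ gives $K_f^{n+1}\leqslant C\deg\sE_m$,
but both $m$ and $C$ then depend on the volume of $F$. The problem is whether, as
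for curves, there is a bound independent of the fiber. To our knowledge this has
remained open.

In this paper we solve the problem. We prove that there is $c_n>0$, depending only
on $n$, such that
\begin{equation}\label{main1}
\deg\sE_m\geqslant c_n\,m^{n+1}K_f^{n+1}
\qquad\text{whenever $m\geqslant 2$ and $\sE_m\neq 0$}
\end{equation}
(Theorem \ref{slopeII_thm}). Neither hypothesis can be dropped. In particular the
statement is false for $m=1$ as soon as $n\geqslant 2$. We also prove that there
is $a=a(n)$ such that
\begin{equation}\label{main2}
(m-1-a)_+^{n+1}K_f^{n+1}\leqslant(n+1)!\deg\sE_m\leqslant(m+a)^{n+1}K_f^{n+1}
\end{equation}
for every $m\geqslant 1$ (Theorem \ref{slopeI_thm}). This holds for all stable
families as well, including those with reducible general fiber, and $m$ need not
be a multiple of the Cartier index. Thus for large $m$ the constant $s$ above can
be taken arbitrarily close to its optimal value $(n+1)!$, for all families at
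once. If the general fiber is Gorenstein, we may take $a=n^2$. In general our
constants $a$ and $c_n$ are not explicit. For $m\leqslant a+1$ we obtain
\eqref{main1} only when the general fiber has canonical singularities.

The proof runs as follows. As in Xiao's method, we write $\deg\sE_m$ as the
integral of the ranks of the Harder--Narasimhan filtration. We compare each rank
with the number of lattice points in a slice of a Newton--Okounkov body. Sections
give lattice points, and this yields the right half of \eqref{main2}; compare
\cite{BC} for the asymptotic theory and \cite{YZ} for effective upper bounds of a
similar kind. Conversely, interior lattice points give adjoint sections by
repeated use of the vanishing theorem. This yields the left half.

For small $m$ the slices may contain no lattice points. If $F$ has large volume,
we then fiber it by subvarieties $G$ of bounded degree and count lattice points
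only in the directions transverse to $G$. A single nonzero $m$-canonical form,
restricted to $G$, extends in a different way for each such point. The fibration
comes from the differentiation argument of Ein, K\"uchle and Lazarsfeld \cite{EKL},
used as in the work of Nakamaye \cite{Na}, Hwang--Keum \cite{HK} and Ambro--Ito
\cite{AI}. Lifting forms from bounded fibers on varieties of large volume also
appears in \cite{CJ}. The resulting statement, Proposition \ref{key_prop}, is
modeled on the theorems of Hensley \cite{He} and Pikhurko \cite{Pi} about lattice
polytopes with an interior lattice point.

The paper is arranged as follows. Section \ref{prelim_section} collects the known
results that we use. In Section \ref{fib_section} we introduce polarized fibrations
and relate multiplier ideals to the Harder--Narasimhan filtration. In Section
\ref{local_section} we construct adjoint sections with prescribed vanishing along a
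subvariety. Section \ref{slopeI_section} contains the proof of \eqref{main2}.
In Section \ref{special_section} we construct and study the subvarieties $G$, and
in Section \ref{slopeII_section} we prove \eqref{main1}. Section
\ref{moduli_section} gives the consequences for moduli spaces and the examples
that show the hypotheses are needed.

\begin{nott}
The ground field is $\C$, and $B$ is always a smooth projective curve. A
\emph{fibration} is a surjective projective morphism with connected fibers.
We set $x_+:=\max\{x,0\}$, $\mathbf 1:=(1,\dots,1)$,
$|\alpha|:=\sum\alpha_i$ and
$\Sigma:=\{\alpha\in\R_{\geqslant 0}^e\mid|\alpha|\leqslant 1\}$.

For a prime divisor $E$ over $Z$, the log discrepancy is written $A_Z(E)$. For an
effective $\Q$-divisor $D$ on a smooth variety $Z$, the multiplier ideal is
written $\sJ(D)$. A section $s$ of a line bundle lies in $\sJ(D)$ if and only if
$A_Z(E)+\ord_Es>\ord_ED$ for all $E$. We often use the same letter for a divisor
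and its pullback under a birational morphism.
\end{nott}

\section{Preliminaries}\label{prelim_section}

\subsection{Vector bundles on curves}

Let $\sE$ be a vector bundle on $B$. For $t\in\R$, let $\sE^t$ be the largest step
of the Harder--Narasimhan filtration with $\mu_{\min}\geqslant t$, or zero if there
is none. It contains every subsheaf with $\mu_{\min}\geqslant t$. The number
\[
\deg^+\sE:=\int_0^\infty\rk\sE^t\,dt
\]
is the largest degree of a subsheaf of $\sE$. Hence it is monotone under
inclusions. It is additive on direct sums and equals $\deg\sE$ if $\sE$ is nef.
We have $\mu_{\min}(\Sym^q\sE)=q\mu_{\min}(\sE)$, and $\sE$ is globally generated
if $\mu_{\min}(\sE)>2g(B)-1$. If $\sE$ is semistable of slope $\mu$, then the
tautological class of $\pr(\sE)$ minus $\mu$ times a fiber is nef. See
\cite[\S 6.4]{L}.

\subsection{Multiplier ideals}

We use the following standard form of the extension theorem.

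\begin{lemma}\label{ext_lem}
Let $Z$ be a smooth projective variety, $S\subset Z$ a smooth prime divisor, and
$D$ an effective $\Q$-divisor not containing $S$. Let $N$ be a divisor such that
$N-D$ is nef and big, and let $0<\eta\leqslant 1$. Then every section of
$\sO_S(K_S+N|_S)\otimes\sJ(D|_S)$ extends to a section of
$\sO_Z(K_Z+S+N)\otimes\sJ((1-\eta)S+D)$.
\end{lemma}

\begin{proof}
Let $p\colon Z'\to Z$ be a log resolution of $S+D$ and let $S'$ be the strict
transform of $S$. Set $N':=p^*N-\lfloor p^*D\rfloor$. The given section is a section
of $K_{S'}+N'|_{S'}$. It extends to $K_{Z'}+S'+N'$, since $H^1(K_{Z'}+N')=0$ by the
Kawamata--Viehweg vanishing theorem. The extension lies in the required ideal
because
$p^*S-S'+\lfloor p^*D\rfloor\geqslant\lfloor(1-\eta)p^*S+p^*D\rfloor$.
\end{proof}

\subsection{Convex bodies}\label{body_section}

Let $L$ be a big $\Q$-divisor on a smooth projective $k$-fold with an admissible
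flag, and let $\val$ be the flag valuation. The \emph{Newton--Okounkov body} of $L$
is the closure of $\{\val(D)\mid 0\leqslant D\sim_\Q L\}$. It is compact and convex,
of volume $\vol(L)/k!$ \cite[Theorem 2.3]{LM}. The set of values is closed under
rational convex combinations, so it contains every rational interior point of
the body.

\begin{lemma}\label{convex_lem}
Let $C\subset\R^e$ be a convex body.
\begin{enumerate}
\item\label{convex1}
For any $w\in\R^e$, the set $\operatorname{int}C+w+[0,1]^e$ contains at least
$\vol C$ lattice points.
\item\label{convex2}
If $e\leqslant n$, $C\subset[0,\rho]^e$ and $\vol C\geqslant\rho^e/n!$, then $C$
contains a translate of $[0,\gamma\rho]^e$, where $\gamma:=1/(n^2\cdot n!)$.
\end{enumerate}
\end{lemma}

\begin{proof}
\eqref{convex1} The map $x\mapsto\lceil x+w\rceil$ sends $\operatorname{int}C$ to such
lattice points, and its fibers have volume at most one.

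\eqref{convex2} The volume of a convex body is at most its inradius times its
surface area. The surface area of $C$ is at most $2e\rho^{e-1}$, so its inradius
is at least $\rho/(2e\cdot n!)$.
\end{proof}

\subsection{Seshadri constants}

For a nef $\Q$-divisor $L$ on a projective variety, $\varepsilon(L)$ denotes its
Seshadri constant at a very general point.

\begin{thm}\label{known_thm}
\begin{enumerate}
\item\label{known1}
{\rm(\cite[Theorem 1.3]{HMX})} There is an integer $r_n>0$ such that
$|r_n(K_V+D)|$ is birational for every $n$-dimensional projective log canonical
pair $(V,D)$ with $D$ reduced $($possibly zero$)$ and $K_V+D$ big.
\item\label{known2}
{\rm(\cite[Theorem 1]{EKL})} If $L$ is a nef and big Cartier divisor on a
projective variety of dimension $n$, then $\varepsilon(L)\geqslant 1/n$.
\item\label{known3}
{\rm(\cite[Theorem 5.1.17]{L})} If $L$ is ample and $\varepsilon'>0$ is a rational
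number less than its Seshadri constant at a smooth point $x$, then $qL$ separates
$q\varepsilon'$-jets at $x$ for all large and divisible $q$.
\end{enumerate}
\end{thm}

If $K_V+D$ is ample in \eqref{known1}, then
\begin{equation}\label{sesh_eq}
\varepsilon(K_V+D)\geqslant 1/r_n.
\end{equation}
Indeed, for a curve $C$ through a general point $x$, some member of
$|r_n(K_V+D)|$ passes through $x$ and does not contain $C$.

\section{Fibrations and related objects}\label{fib_section}

In this section we fix the classes of fibrations to be studied, and give a way to
produce elements of the Harder--Narasimhan filtration.

\subsection{Fibrations of general type and stable families}

\begin{definition}\label{fib_dfn}
\begin{enumerate}
\item
A \emph{fibration of general type} is a fibration $f\colon X\to B$ with $X$ smooth
and with general fiber of general type. Its relative canonical model $\bar X\to B$
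exists by \cite{BCHM}. We set $K_f^{n+1}:=K_{\bar X/B}^{n+1}$ and
$\sE_m:=f_*\omega_{X/B}^{\otimes m}$, where $n$ is the relative dimension.
\item
A \emph{stable family} is a flat fibration $f\colon X\to B$ such that $(X,X_b)$ is
semi log canonical for all $b\in B$ and $K_{X/B}$ is $f$-ample (see \cite{K23}).
We set $K_f^{n+1}:=K_{X/B}^{n+1}$ and $\sE_m:=f_*\omega_{X/B}^{[m]}$.
\end{enumerate}
\end{definition}

\begin{thm}[{\cite{Ka}, \cite{F18}; see also \cite[\S 1]{F14}}]\label{nef_thm}
In both cases $\sE_m$ is nef for every $m\geqslant 1$.
\end{thm}

Applying this to a large and divisible $m$, we see that $K_{\bar X/B}$
(resp.\ $K_{X/B}$) is nef.

Suppose that the general fiber of a stable family has canonical singularities.
Then so does $X$, because $A_X(E)\geqslant\ord_EX_b\geqslant 1$ for any $E$
centered in a fiber $X_b$. Hence $X$ is the relative canonical model of its
resolution, and the two definitions of $K_f^{n+1}$ and $\sE_m$ agree.

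\subsection{Polarized fibrations}

\begin{definition}\label{pol_dfn}
A \emph{polarized fibration} $(f\colon X\to B,L)$ consists of a fibration with $X$
smooth of dimension $n+1$ and a $\Q$-divisor $L=\pi^*\bar L$. Here
$\pi\colon X\to\bar X$ is a birational morphism over $B$ onto a normal projective
variety, and $\bar L$ is nef and is ample over $B$. We set
$\varepsilon(f,L):=\varepsilon(L|_F)>0$ for a very general fiber $F$.
\end{definition}

Note that $\bar L$ plus any positive multiple of a fiber is ample. The next lemma
is a variant of the semipositivity theorems of Koll\'ar and Viehweg
(see \cite{V}).

\begin{lemma}\label{HN_lem}
Let $f\colon X\to B$ be a fibration with $X$ smooth, and let $F=X_b$ be a smooth
fiber. Let $M$ be a divisor, $D$ an effective $\Q$-divisor not containing $F$, and
$t$ a rational number such that $M-D-tF$ is nef and big. Set
$\sE:=f_*\sO_X(K_{X/B}+M)$. Then the image of $\sE^t\otimes\C(b)$ in
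$H^0(F,K_F+M|_F)$ contains every section that lies in $\sJ(D|_F)$.
\end{lemma}

\begin{proof}
Set $\sG:=f_*(\sO_X(K_{X/B}+M)\otimes\sJ(D))\subset\sE$. By Lemma \ref{ext_lem},
applied with $S=F$, $\eta=1$ and $N=M+kF$ for $k\gg 0$, each section in question
extends to a section of $\sG$ near $b$. So it suffices to show that
$\mu_{\min}(\sG)\geqslant t$.

Let $p\colon Y\to X$ be a log resolution of $D$, and set $h:=f\circ p$ and
$N:=p^*M-\lfloor p^*D\rfloor$. Then $\sG=h_*\sO_Y(K_{Y/B}+N)$. Let $B_0\subset B$ be
a finite set outside which $(Y,\Supp p^*D)$ is log smooth over $B$.

Assume that $\sG$ has a semistable quotient bundle $\sQ$ of rank $r$ and slope
$\mu<t$. Let $\xi$ and $\phi$ be the tautological class and the fiber class of
$\pr(\sQ)$. For rational $\delta>0$ the class $\xi-(\mu-\delta)\phi$ is ample. Let
$C$ be a general complete intersection curve of members of a large multiple of it.
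Then $C$ is smooth, $\tau\colon C\to B$ is \'etale over $B_0$, and
$(\xi\cdot C)=(\mu+(r-1)\delta)\deg\tau$. For small $\delta$ we obtain a quotient
line bundle $\xi_C$ of $\tau^*\sG$ with $\deg\xi_C<t\deg\tau$.

The variety $Y\times_BC$ is smooth, and the pullback of the fractional part
$\{p^*D\}$ has simple normal crossing support and the same coefficients. On this
variety $N-\{p^*D\}-\xi_C$ is nef and big. The Kawamata--Viehweg vanishing theorem
and flat base change give $H^1(C,\tau^*\sG\otimes\omega_C\otimes\xi_C^{-1})=0$.
But this group surjects onto $H^1(C,\omega_C)\neq 0$, a contradiction.
\end{proof}

\section{Local properties}\label{local_section}

In this section we study the vanishing of adjoint sections along a subvariety with
trivial normal bundle.

\subsection{Framed subvarieties}

Let $Z$ be a smooth projective variety. A \emph{framed subvariety} is a smooth
connected subvariety $G\subset Z$ of codimension $e\geqslant 1$, together with
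regular functions $y_1,\dots,y_e$ on a neighborhood of $G$ that generate its
ideal. Our examples will be points and general fibers of fibrations.

Let $\mu\colon Z_0\to Z$ be the blowing up of $G$. The exceptional divisor is
$Z_1=\pr^{e-1}\times G$, and $-Z_1|_{Z_1}$ is the hyperplane class $h$. Set
\[
Z_{i+1}:=\{y_1=\dots=y_i=0\}\subset Z_1\qquad(1\leqslant i\leqslant e-1),
\]
so that $Z_e\simeq G$.

\begin{definition}\label{nu_dfn}
Let $D$ be an effective $\Q$-divisor on $Z$. Put $D_0:=\mu^*D$. Inductively, let
$u_i$ be the coefficient of $Z_i$ in $D_{i-1}$, and put
$D_i:=(D_{i-1}-u_iZ_i)|_{Z_i}$. We set
\[
\nu(D):=(u_2,\dots,u_e,\ u_1-u_2-\dots-u_e),\qquad D_G:=D_e.
\]
For a big $\Q$-divisor $L$, let $\Delta_G(L)\subset\R^e$ be the closure of
$\{\nu(D)\mid 0\leqslant D\sim_\Q L\}$.
\end{definition}

Suppose that $D=\dv s$, and that $\sum_{|\alpha|=k}s_\alpha y^\alpha$ is the initial
form of $s$ along $G$. Then $\nu(s):=\nu(D)$ is the lexicographically smallest
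$\alpha$ with $s_\alpha\neq 0$, and $D_G=\dv s_\alpha$. This gives the following
facts.
\begin{itemize}
\item
Both $\nu(D)$ and $D_G$ are additive in $D$. We have $\nu(D)\in\Q_{\geqslant 0}^e$
and $|\nu(D)|=\ord_GD$. The class of $D_G$ is the restriction of the class of $D$.
\item
If $G\not\subset\Supp D$, then $\nu(D)=0$ and $D_G=D|_G$.
\item
Sections with distinct values of $\nu$ are linearly independent. If $G$ is a
point, then a $k$-dimensional space of sections has exactly $k$ values.
\end{itemize}
As in Section \ref{body_section}, every rational interior point of $\Delta_G(L)$
is a value $\nu(D)$.

\subsection{Adjoint sections with prescribed vanishing}

\begin{proposition}\label{lift_prop}
Let $G\subset Z$ be a framed subvariety, $M$ a divisor, and $D$ an effective
$\Q$-divisor. Assume that
\begin{enumerate}
\item
$M-D$ is ample,
\item
$\beta:=\nu(D)$ belongs to $\Z_{\geqslant 1}^e$, and
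\item
$H^0(G,\sO_G(K_G+M|_G)\otimes\sJ(D_G))\neq 0$.
\end{enumerate}
Then there is $s\in H^0(Z,K_Z+M)$ with $\nu(s)=\beta-\mathbf 1$ that lies in
$\sJ(\theta D)$ for every $\theta<1$. The third condition is automatic if $G$ is a
point.
\end{proposition}

\begin{proof}
The ideal $\sJ(\theta D)$ is constant for $\theta<1$ close to $1$. So it suffices
to treat $\theta=1-\delta$ for one small rational $\delta>0$.

We use the notation of Definition \ref{nu_dfn}; all $u_i$ are positive integers.
Put $A:=M-D$, $M_0:=\mu^*M$ and $M_i:=(M_{i-1}-u_iZ_i)|_{Z_i}$. Then $M_i-D_i$ is
the pullback of $A$, and $M_e\sim M|_G$. We construct nonzero sections $s_i$ of
$\sO_{Z_i}(K_{Z_i}+M_i)\otimes\sJ(\theta D_i)$ by descending induction on $i$.
The section $s_e$ exists by assumption.

Suppose that $s_i$ is given, with $i\geqslant 1$. On $Z_{i-1}$, set
$N:=M_{i-1}-u_iZ_i$ and $D':=\theta(D_{i-1}-u_iZ_i)$. Then
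\[
N-D'\sim_\Q
\begin{cases}
\mu^*(\theta A+\delta M)-\delta u_1Z_1 & \text{if }i=1,\\
(\theta A+\delta M)|_G+\delta(\beta_i+\dots+\beta_e)h & \text{if }i\geqslant 2.
\end{cases}
\]
In both cases this is ample for small $\delta$. By Lemma \ref{ext_lem} with
$\eta=\delta u_i$, the section $s_i$ extends to a section of $K_{Z_{i-1}}+Z_i+N$
that lies in $\sJ((1-\delta u_i)Z_i+D')$. Multiply it by the equation of
$(u_i-1)Z_i$. We obtain a section $s_{i-1}$ of $K_{Z_{i-1}}+M_{i-1}$ that lies in
$\sJ(\theta u_iZ_i+D')=\sJ(\theta D_{i-1})$. It vanishes along $Z_i$ to order
exactly $u_i-1$, with leading term $s_i$.

Finally, $s_0$ descends to a section $s$ of $\sO_Z(K_Z+M)\otimes\sJ(\theta D)$.
Since $K_{Z_0/Z}=(e-1)Z_1$, we have $\ord_Gs=u_1-e$. Therefore
$\nu(s)=\beta-\mathbf 1$.
\end{proof}

\section{Slope inequalities, I}\label{slopeI_section}

We prove the inequalities that are asymptotically sharp in $m$.

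\begin{thm}\label{slopeI_thm}
Let $f$ be a fibration of general type or a stable family, of relative dimension
$n$, and set $a:=nr_n$. Then for every $m\geqslant 1$,
\[
(m-1-a)_+^{n+1}K_f^{n+1}\leqslant(n+1)!\deg\sE_m\leqslant(m+a)^{n+1}K_f^{n+1}.
\]
If $\ell$ times the canonical divisor is Cartier on the general fiber
$($on its canonical model, for a fibration of general type$)$, then the same
inequalities hold with $a=\ell n^2$.
\end{thm}

We first prove a version for polarized fibrations and then deduce the theorem.

\subsection{The case of polarized fibrations}\label{pol_section}

\begin{proposition}\label{pol_prop}
Let $(f\colon X\to B,L)$ be a polarized fibration, let $k$ be a positive integer,
and set $\varepsilon:=\varepsilon(f,L)$. Then
\begin{align}
(n+1)!\deg^+f_*\sO_X(\lfloor kL\rfloor)
&\leqslant(k+n/\varepsilon)^{n+1}L^{n+1},\label{upper_eq}\\
(n+1)!\deg^+f_*\sO_X(K_{X/B}+\lceil kL\rceil)
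&\geqslant(k-n/\varepsilon)_+^{n+1}L^{n+1}.\label{lower_eq}
\end{align}
\end{proposition}

\begin{proof}
Take a very general fiber $F=X_b$ and a very general point $x\in F$, framed by
local coordinates on $F$. For an effective $\Q$-divisor $D=tF+D'$ with
$F\not\subset\Supp D'$, set
\[
\val(D):=(t,\nu(D'|_F))\in\Q\times\Q^n.
\]
Up to a unimodular change of coordinates, this is a flag valuation on the blowing
up of $X$ along a smooth curve through $x$ transverse to $F$. If $L$ is big, let
$\Delta$ be the corresponding body. Then $\vol\Delta=L^{n+1}/(n+1)!$. For a subset
$C$ of $\R\times\R^n$, we write $C_t$ for its slice over $t$.

\emph{Step 1:} We show that $\{0\}\times\varepsilon\Sigma\subset\Delta$ if $L$ is big.
Let $\alpha\in\Q_{\geqslant 0}^n$ with $|\alpha|<\varepsilon$. By Theorem
\ref{known_thm} \eqref{known3}, $\alpha$ is the value of an effective $\Q$-divisor in
the class of $\bar L$ on the fiber $\bar X_b$. For rational $\delta>0$, the divisor
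$\bar L+\delta\bar X_b$ is ample. By Serre vanishing there is an effective
$D_\delta\sim_\Q L+\delta F$ with $\val(D_\delta)=(0,\alpha)$. Since $L$ is big,
there is an effective $D_*\sim_\Q L-t_0F$ for some rational $t_0>0$. Then
$(t_0D_\delta+\delta D_*)/(t_0+\delta)\sim_\Q L$, and its value tends to $(0,\alpha)$
as $\delta\to 0$. This proves the inclusion. As $[0,1]^n\subset n\Sigma$, convexity
gives
\begin{equation}\label{cube_eq}
\lambda\Delta+(\{0\}\times[0,1]^n)\subset(\lambda+n/\varepsilon)\Delta
\qquad(\lambda>0).
\end{equation}

\emph{Step 2:} We prove \eqref{upper_eq}. Set $\sE:=f_*\sO_X(\lfloor kL\rfloor)$.
Let $t>0$, and let $s$ be a nonzero element of $\sE^t\otimes\C(b)$, viewed as a
section on $F$. For rational $t'\in(0,t)$ and large and divisible $q$, the bundle
$(\Sym^q\sE^t)(-qt'b)$ is globally generated. Hence some section of
$q\lfloor kL\rfloor$ vanishes along $F$ to order $qt'$, with leading term $s^q$.
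Divide its divisor by $q$ and add $\{kL\}$, which does not pass through $x$. We
get an effective $D\sim_\Q kL$ with $\val(D)=(t',\nu(s))$.

In particular $kL-t'F$ is $\Q$-effective. Since $L+t'F$ is big, $L$ is big. So if
$L$ is not big, then $\deg^+\sE=0$ and we are done. If $L$ is big, we have shown
that $(t,\nu(s))\in k\Delta$. There are $\rk\sE^t$ values $\nu(s)$. The cubes
$\nu(s)+[0,1]^n$ have disjoint interiors, so \eqref{cube_eq} gives
\[
\rk\sE^t\leqslant\vol\bigl(((k+n/\varepsilon)\Delta)_t\bigr).
\]
Integration over $t>0$ gives \eqref{upper_eq}.

\emph{Step 3:} We prove \eqref{lower_eq}. We may assume that $L$ is big and that
$\lambda:=k-n/\varepsilon>0$. Set $M:=\lceil kL\rceil$, $\Theta:=M-kL$ and
$\sE:=f_*\sO_X(K_{X/B}+M)$. Note that $x\notin\Supp\Theta$. Let $t$ be a rational
number in the interior of the first projection of $\lambda\Delta$. By
\eqref{cube_eq} and Lemma \ref{convex_lem} \eqref{convex1}, there are at least
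$\vol((\lambda\Delta)_t)$ points $\beta\in\Z^n$ with $(t,\beta)$ in the interior of
$k\Delta$. All their coordinates are positive.

Fix such a $\beta$, and write $L\sim_\Q A+T$ with $A$ ample and $T$ effective. For
small rational $\eta>0$, the point $(t,\beta)-\eta\val(T)$ is interior to
$(k-\eta)\Delta$. So it is the value of an effective $\Q$-divisor in the class
$(k-\eta)L$. Adding $\eta T$, we get an effective $tF+D'$ with value $(t,\beta)$
such that $kL-tF-D'$ is ample. Thus $M-(D'+\Theta)-tF$ is ample.

By Proposition \ref{lift_prop}, there is $s_\beta\in H^0(F,K_F+M|_F)$ with
$\nu(s_\beta)=\beta-\mathbf 1$ that lies in $\sJ(\theta(D'+\Theta)|_F)$ for all
$\theta<1$. For $\theta$ close to $1$, the divisor $M-\theta(D'+\Theta)-tF$ is still
ample. By Lemma \ref{HN_lem}, $s_\beta$ comes from $\sE^t\otimes\C(b)$. The sections
$s_\beta$ are linearly independent, so
$\rk\sE^t\geqslant\vol((\lambda\Delta)_t)$. The left side is a step function of $t$
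and the right side is continuous. Integration gives \eqref{lower_eq}.
\end{proof}

\subsection{The case of fibrations of general type}

After blowing up, we may assume that $\pi\colon X\to\bar X$ is a morphism. Then
$K_{X/B}=L+R$, where $L:=\pi^*K_{\bar X/B}$ and $R$ is effective and exceptional.
The pair $(f,L)$ is a polarized fibration, and
\[
f_*\sO_X(K_{X/B}+\lceil(m-1)L\rceil)\subset\sE_m=f_*\sO_X(\lfloor mL\rfloor).
\]
By \eqref{sesh_eq} and Theorem \ref{known_thm} \eqref{known2}, we have
$n/\varepsilon(f,L)\leqslant a$ for either value of $a$. The assertion follows
from Proposition \ref{pol_prop} and Theorem \ref{nef_thm}.

\subsection{The case of stable families}

A finite base change multiplies $K_f^{n+1}$ and $\deg\sE_m$ by its degree. So we
may assume that each component $\bar X_i$ of the normalization
$\iota\colon\bar X\to X$ has connected fibers over $B$. Let $\bar D$ be the conductor,
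and set $\bar L:=K_{\bar X/B}+\bar D$. This is the pullback of $K_{X/B}$, so it is nef
and is ample over $B$. We have
\[
\iota_*\sO_{\bar X}(K_{\bar X/B}+(m-1)\bar L)\subset\omega_{X/B}^{[m]}
\subset\iota_*\sO_{\bar X}(m\bar L).
\]
Indeed, this is clear at smooth points and at double normal crossing points, and
all three sheaves satisfy $S_2$.

Let $X_i\to\bar X_i$ be a resolution, with induced map $f_i\colon X_i\to B$, and let
$L_i$ be the pullback of $\bar L$. Then $K_f^{n+1}=\sum L_i^{n+1}$ and
\[
\bigoplus_if_{i*}\sO_{X_i}(K_{X_i/B}+\lceil(m-1)L_i\rceil)\subset\sE_m
\subset\bigoplus_if_{i*}\sO_{X_i}(\lfloor mL_i\rfloor).
\]
The general fiber of $(\bar X_i,\bar D)$ is log canonical with reduced boundary.
Hence $n/\varepsilon(f_i,L_i)\leqslant a$ as before. Proposition \ref{pol_prop} and
Theorem \ref{nef_thm} again give the assertion. This finishes the proof of Theorem
\ref{slopeI_thm}.

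\section{Special subvarieties}\label{special_section}

In this section we construct a fibration whose fibers have small degree and have
a large body $\Delta_G(L)$. We then bound the singularities of divisors on such
fibers.

\subsection{Construction}

Let $F$ be a smooth projective $n$-fold and $L$ a semiample and big $\Q$-divisor.
For $x\in F$ and rational $t>0$, set
\[
Z_t(x):=\bigcap\{\Supp D\mid 0\leqslant D\sim_\Q L,\ \mult_xD\geqslant t\}.
\]
We put these sets in a family. Let $K:=\C(F)$. For $qL$ Cartier, regard an element
$\sigma\in K\otimes H^0(F,qL)$ as a section over $U\times F$, for some dense open
$U\subset F$. Take the common zero locus in $\operatorname{Spec}K\times F$ of all
$\sigma$, for all $q$, that vanish to order at least $qt$ along the diagonal. Let
$\sZ_t\subset F\times F$ be its closure.

For each $q$ and each order, the kernel of the jet map commutes with base change
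over a dense open subset of $F$. Hence, for very general $x$, every section
vanishing to a given order at $x$ is the specialization of some $\sigma$ vanishing
to that order along the diagonal. In particular $Z_t(x)$ is the fiber of $\sZ_t$
over $x$.

Let $n+\delta(t)$ be the largest dimension of a component of $\sZ_t$ containing the
diagonal. The function $\delta$ is nonnegative and nondecreasing. If $t^n<L^n$,
then $\delta(t)<n$ by counting constants.

\begin{proposition}\label{gap_prop}
Let $t>0$ and $T\geqslant 2t$ be rational numbers with $\delta(t)=\delta(T)=d<n$.
Set $e:=n-d$. After replacing $F$ by a higher smooth model, there is a fibration
$F\to Y$ whose very general fiber $G$ has dimension $d$ and satisfies the
following:
\begin{enumerate}
\item\label{gap1}
$(L^d\cdot G)\leqslant 2^nt^d$.
\item\label{gap2}
$\vol\Delta_G(L)\geqslant L^n/(n!\,2^nt^d)$.
\item\label{gap3}
$\Delta_G(L)$ contains a translate of $[0,\gamma T/2]^e$.
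\end{enumerate}
Here $G$ is framed by local coordinates on $Y$, and $\gamma$ is as in Lemma
\ref{convex_lem}.
\end{proposition}

\begin{proof}
Let $W$ be a component of $\sZ_t$ of dimension $n+d$ containing the diagonal. It is
also a component of $\sZ_T$. Let $W_x$ be its fiber over $x$.

\begin{claim}[{cf.\ \cite[Proposition 2.3]{EKL}}]\label{diff_claim}
Let $x$ be very general and $t'>t$. If $0\leqslant D\sim_\Q L$ and
$\mult_xD\geqslant t'$, then $\mult_zD\geqslant t'-t$ for every $z\in W_x$.
\end{claim}

\begin{proof}
An equation of $qD$ is the specialization of some $\sigma$ of order at least $qt'$
along the diagonal. Let $k$ be the order of $\sigma$ along $W$. Since $W$ dominates
the second factor, vector fields on the first factor span the normal space of $W$
at a general point. So some $k$-th derivative of $\sigma$ with respect to the first
factor does not vanish on $W$. This derivative belongs to $K\otimes H^0(F,qL)$ and
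has order at least $qt'-k$ along the diagonal. As $W\subset\sZ_t$, we must have
$qt'-k<qt$. Multiplicities do not drop under specialization, so the claim follows.
\end{proof}

\emph{Step 1:} We construct the fibration. Let $(x,z)$ be a very general point of
$W$. Then both $x$ and $z$ are very general in $F$. The point $z$ lies on exactly
one component $G$ of $Z_T(x)$, and $G$ is a $d$-dimensional component of $W_x$.
Since $T\geqslant 2t$, Claim \ref{diff_claim} gives
\[
W_z\subset Z_t(z)\subset Z_T(x).
\]
The geometric components of the generic fiber of $W$ are conjugate over $K$, and
the diagonal is a $K$-point of that fiber. Hence every component of $W_z$ has
dimension $d$ and passes through $z$. It follows that $W_z=G$. So a very general
fiber of $W$ is irreducible, and $W_x=G=W_z$.

Thus the rational map $x\mapsto[W_x]$ to the Chow variety is constant on a general
$W_x$. Since $x\in W_x$, the closures of its general fibers are the $W_x$. We
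resolve this map and obtain $F\to Y$. The modification is an isomorphism at the
generic point of a very general fiber $G$. Fix a very general $x\in G$. By Claim
\ref{diff_claim}, the divisors $D\sim_\Q L$ with $\mult_xD\geqslant T$ have
$\ord_GD\geqslant T/2$. Moreover, $G$ is a component of the intersection of their
supports.

\emph{Step 2:} Let $\mu$ be the blowing up of $G$, with exceptional divisor $E$.
We show that
\begin{equation}\label{bezout_eq}
\vol(\mu^*L-\rho E)\leqslant L^n-\rho^e(L^d\cdot G)
\end{equation}
for rational $\rho\in(0,T/2]$. Let $q$ be large and divisible. Consider the members
of $|qL|$ with $\ord_G\geqslant q\rho$. By Step 1, $G$ is a component of the base
locus of this system. Let $M_q$ be its moving part on a resolution.

Intersect $e$ general members of the system. Then $G$ is a proper component of the
intersection, of multiplicity at least $(q\rho)^e$. The components outside the base
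locus are also proper, and their total degree with respect to $qL$ is
$(M_q^e\cdot(qL)^d)$. Since $qL$ is globally generated, all other distinguished
varieties contribute nonnegatively \cite[Theorem 12.2]{Fu}. Hence
\[
(qL)^n\geqslant(q\rho)^e((qL)^d\cdot G)+(M_q^e\cdot(qL)^d)
\geqslant q^n\rho^e(L^d\cdot G)+M_q^n.
\]
By \cite[Theorem 11.4.7]{L}, $M_q^n/q^n$ approximates $\vol(\mu^*L-\rho E)$. This
proves \eqref{bezout_eq}.

By Claim \ref{diff_claim}, $\mult_xD\geqslant 2t$ implies $\ord_GD\geqslant t$. So
$\vol(\mu^*L-tE)\geqslant L^n-(2t)^n$. Comparison with \eqref{bezout_eq} gives
\eqref{gap1}.

\emph{Step 3:} Complete the flag of Section \ref{local_section} by a flag of $G$.
Let $\Delta\subset\R^e\times\R^d$ be the body of $\mu^*L$, with $\nu$ as the first
$e$ coordinates. Since $D_G\sim_\Q L|_G$, the body $\Delta$ lies in the product of
$\Delta_G(L)$ and the body of $L|_G$. The latter has volume $(L^d\cdot G)/d!>0$.
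As $\vol\Delta=L^n/n!$, we obtain \eqref{gap2} from \eqref{gap1}.

Put $\rho:=T/2$. The part of $\Delta$ where $|\nu|>\rho$ lies in a translate of the
body of $\mu^*L-\rho E$. By \eqref{bezout_eq}, the remaining part has volume at
least $\rho^e(L^d\cdot G)/n!$. Therefore
$\vol(\Delta_G(L)\cap\rho\Sigma)\geqslant\rho^e/n!$. Now \eqref{gap3} follows from
Lemma \ref{convex_lem} \eqref{convex2}.
\end{proof}

\subsection{Divisors on subvarieties of bounded degree}

\begin{lemma}\label{bounded_lem}
For integers $d\geqslant 0$, $r\geqslant 1$ and a number $v>0$, there is a rational
$\kappa=\kappa(d,r,v)\in(0,1]$ with the following property. Let $G$ be a smooth
projective $d$-fold and $L$ a nef $\Q$-divisor with $L^d\leqslant v$. Assume that
$rL-H$ is $\Q$-effective for some base point free divisor $H$ that defines a
birational morphism onto its image. Then
\[
A_G(E)+\frac1m\ord_E\sigma>\ord_ED
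\]
for every prime divisor $E$ over $G$, every nonzero $\sigma\in H^0(G,mK_G)$ with
$m\geqslant 1$, and every effective $D\sim_\Q cL$ with $0\leqslant c\leqslant\kappa$.
\end{lemma}

\begin{proof}
We may assume that $d\geqslant 1$. General sections of $H$ map $G$ birationally
onto a hypersurface $G_0\subset\pr^{d+1}$ of degree $H^d\leqslant r^dv$. These
hypersurfaces form a bounded family. By Noetherian induction, there is
$k=k(d,r,v)$ such that each $G_0$ has a resolution $\bar G$ with a very ample
divisor $\bar A$ for which $kH-\bar A$ is linearly equivalent to an effective
divisor.

Let $p\colon\hat G\to G$ and $\bar p\colon\hat G\to\bar G$ be a common resolution,
and set $\bar D:=\bar p_*p^*D$. Since $D$ is nef, the negativity lemma gives
$p^*D\leqslant\bar p^*\bar D$. Since $L$, $H$ and $\bar A$ are nef,
\[
(\bar D\cdot\bar A^{d-1})=c\,(p^*L\cdot(\bar p^*\bar A)^{d-1})\leqslant c(kr)^{d-1}v.
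\]
Choose $\kappa$ with $\kappa(kr)^{d-1}v<1$. Then $\bar D$ has multiplicity less than
one at every point, so $(\bar G,\bar D)$ is klt \cite[Proposition 9.5.13]{L}. Thus
$A_{\bar G}(E)>\ord_E\bar D\geqslant\ord_ED$.

The number $A_G(E)+\frac1m\ord_E\sigma$ equals $1+j/m$, where $j$ is the order of
the $m$-canonical form $\sigma$ along $E$ on a model containing $E$. So it can also
be computed on $\bar G$. As $\sigma$ is regular on $\bar G$, it is at least
$A_{\bar G}(E)$.
\end{proof}

\section{Slope inequalities, II}\label{slopeII_section}

We prove the upper bound for the slope for every $m\geqslant 2$.

\begin{thm}\label{slopeII_thm}
For every $n\geqslant 1$ there is $c_n>0$ with the following property. Let
$f\colon X\to B$ be a fibration of general type of relative dimension $n$. If
$m\geqslant 2$ and $\sE_m\neq 0$, then
\[
\deg\sE_m\geqslant c_n\,m^{n+1}K_f^{n+1}.
\]
\end{thm}

The main step concerns a single fiber.

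\subsection{Pluricanonical forms on a fiber}

Let $V$ be a projective $n$-fold with canonical singularities and with $K_V$ ample.
For a resolution $F\to V$, write $K_F=L+R$, where $L$ is the pullback of $K_V$.
Then $R\geqslant 0$. For $0\neq s\in H^0(F,mK_F)$, the divisor
$\Gamma_s:=\dv s-mR\sim_\Q mL$ is effective.

\begin{proposition}\label{key_prop}
There is a rational $c=c(n)\in(0,1)$ with the following property. Let $m\geqslant 2$
with $H^0(F,mK_F)\neq 0$, and let $P\sim_\Q L$ be effective. Then
\[
h^0\bigl(F,\sO_F(mK_F)\otimes\sJ((m-1)R+cP)\bigr)\geqslant cL^n.
\]
\end{proposition}

\begin{proof}
Since $A_V(E)=A_F(E)+\ord_ER$, a section $s$ lies in the ideal above if and only if
\begin{equation}\label{integrable_eq}
A_V(E)+\ord_E\Gamma_s>c\ord_EP\qquad\text{for all }E.
\end{equation}
This condition does not depend on $F$, so we may blow up freely. We may assume
that the moving part $H$ of $|r_nK_F|$ is base point free. It defines a birational
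morphism, and $r_nL-H$ is $\Q$-effective. Fix $0\neq s_0\in H^0(F,mK_F)$.

Define constants depending only on $n$ as follows. Put $t_0:=1$, and for
$0\leqslant d\leqslant n-1$ put
\[
v_d:=2^nt_d^d,\qquad b_d:=\frac{\kappa(d,r_n,v_d)}3,\qquad
t_{d+1}:=\max\Bigl\{2t_d,\ \frac4{\gamma b_d}\Bigr\}.
\]

{\noindent\textbf{The case $L^n\leqslant t_n^n$:}}
We have
\[
A_V(E)+\ord_E\Gamma_{s_0}\geqslant A_V(E)+\frac1m\ord_E\Gamma_{s_0}
=A_F(E)+\frac1m\ord_Es_0.
\]
By Lemma \ref{bounded_lem}, $s_0$ satisfies \eqref{integrable_eq} for
$c\leqslant\kappa(n,r_n,t_n^n)$. This one section suffices if also
$c\leqslant t_n^{-n}$.

{\noindent\textbf{The case $L^n>t_n^n$:}}
Now $0\leqslant\delta(t_0)\leqslant\dots\leqslant\delta(t_n)\leqslant n-1$. Let
$d\geqslant 0$ be the least integer with $\delta(t_{d+1})\leqslant d$. Then
$\delta(t_d)\geqslant d$, so $\delta(t_d)=\delta(t_{d+1})=d$. Apply Proposition
\ref{gap_prop} with $t=t_d$ and $T=t_{d+1}$, and put $b:=b_d$ and $e:=n-d$.

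On the new model $F$, write $L\sim_\Q A+N$ with $A$ ample and with $A$, $N$
effective. Choose a very general fiber $G$. It is not contained in the support of
$\dv s_0$, $P$, $A$ or $N$. Also $(G,L|_G,H|_G)$ satisfies the hypotheses of Lemma
\ref{bounded_lem} with $r=r_n$ and $v=v_d$. The form $\sigma:=s_0|_G$ is a nonzero
section of $mK_G$.

By Proposition \ref{gap_prop} \eqref{gap3} and the choice of $t_{d+1}$, the body
$\frac b2\Delta_G(L)$ contains a translate of $[0,1]^e$. Since
$b\Delta_G(L)=\frac b2\Delta_G(L)+\frac b2\Delta_G(L)$, Lemma \ref{convex_lem}
\eqref{convex1} and Proposition \ref{gap_prop} \eqref{gap2} show that the interior
of $b\Delta_G(L)$ contains at least
\begin{equation}\label{count_eq}
\Bigl(\frac b2\Bigr)^e\frac{L^n}{n!\,v_d}
\end{equation}
lattice points. Let $\beta$ be one of them; it belongs to $\Z_{\geqslant 1}^e$.
Choose an effective $D_\beta\sim_\Q bL$ with $\nu(D_\beta)=\beta$, and set
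\[
M:=(m-1)K_F,\qquad
D:=(m-1)R+\frac{m-1-3b}m\Gamma_{s_0}+bP+bN+D_\beta.
\]
This divisor is effective, because $3b\leqslant 1\leqslant m-1$. We have
$M-D\sim_\Q bA$ and $\nu(D)=\beta$. Moreover,
\[
D_G\leqslant\frac{m-1}m\dv\sigma+D',\qquad
D':=b(P+N+A)|_G+(D_\beta)_G\sim_\Q 3bL|_G.
\]
By Lemma \ref{bounded_lem}, $A_G(E)+\frac1m\ord_E\sigma>\ord_ED'$ for every $E$ over
$G$. Hence $\sigma$ lies in $\sJ(D_G)$.

Proposition \ref{lift_prop} now gives $s_\beta\in H^0(F,mK_F)$ with
$\nu(s_\beta)=\beta-\mathbf 1$, such that
$A_F(E)+\ord_Es_\beta\geqslant\ord_ED$ for all $E$ over $F$. Since
$D\geqslant(m-1)R+bP$, we get
\[
A_V(E)+\ord_E\Gamma_{s_\beta}\geqslant b\ord_EP.
\]
The left side is positive, so \eqref{integrable_eq} holds for $c\leqslant b/2$. The
sections $s_\beta$ are linearly independent, and their number is at least
\eqref{count_eq}. There are only finitely many values of $d$, so one constant $c$
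works in all cases.
\end{proof}

\subsection{Proof of Theorem \ref{slopeII_thm}}

As in Section \ref{slopeI_section}, write $K_{X/B}=L+R$ with
$L=\pi^*K_{\bar X/B}$. By Theorem \ref{nef_thm}, we may assume that $L$ is big. Let
$v$ be the canonical volume of the general fiber. Let $\Delta$ be the body of $L$
from Section \ref{pol_section}, taken at a fiber $F_0$, and let $\tau>0$ be the
maximum of its first coordinate. Every slice of $\Delta$ lies in the body of
$L|_{F_0}$, which has volume $v/n!$. Hence
\begin{equation}\label{tau_eq}
K_f^{n+1}\leqslant(n+1)\tau v.
\end{equation}

For rational $\tau'\in(0,\tau)$, choose an effective $P\sim_\Q L-\tau'F_0$. Let $F$
be a general fiber. It is a resolution of its canonical model, with discrepancy
divisor $R|_F$, and $P|_F\sim_\Q L|_F$. Let $c$ be as in Proposition \ref{key_prop},
and set $M:=(m-1)K_{X/B}$ and $D:=(m-1)R+cP$. Then
\[
M-D-c\tau'F\equiv(m-1-c)L
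\]
is nef and big. By Lemma \ref{HN_lem} and Proposition \ref{key_prop}, the rank of
$(\sE_m)^{c\tau'}$ is at least $cv$. Since $\sE_m$ is nef, we get
$\deg\sE_m\geqslant c^2\tau'v$. Letting $\tau'\to\tau$ and using \eqref{tau_eq}, we
obtain
\[
\deg\sE_m\geqslant\frac{c^2}{n+1}K_f^{n+1}.
\]
This proves the theorem for $m\leqslant 2(nr_n+1)$. For larger $m$, Theorem
\ref{slopeI_thm} gives $(n+1)!\deg\sE_m\geqslant(m/2)^{n+1}K_f^{n+1}$. The proof is
complete.\qed

\section{Moduli spaces and examples}\label{moduli_section}

Let $\sM_{n,v}$ be the moduli stack of stable varieties of dimension $n$ and volume
$v$. For $m\geqslant 2$, the classes $\lambda_m$ and $\lambda_{\CM}$ have degrees
$\deg\sE_m$ and $K_f^{n+1}$ on a curve $B\to\sM_{n,v}$ (see \cite[\S 5]{CTV}). The
class $\lambda_{\CM}$ is ample \cite[Theorem 1.1]{PX}.

\begin{corollary}\label{moduli_cor}
Let $m\geqslant 2$ and $a=nr_n$. The following hold for every $v$.
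\begin{enumerate}
\item\label{moduli1}
The classes
\[
\lambda_m-\frac{(m-1-a)_+^{n+1}}{(n+1)!}\lambda_{\CM}
\qquad\text{and}\qquad
\frac{(m+a)^{n+1}}{(n+1)!}\lambda_{\CM}-\lambda_m
\]
are nef on $\sM_{n,v}$.
\item\label{moduli2}
Let $S\to\sM_{n,v}$ be a morphism from a smooth projective variety. Assume that
the general fiber of the family has canonical singularities and a nonzero
$m$-canonical form. Then $\lambda_m-c_nm^{n+1}\lambda_{\CM}$ is pseudo-effective
on $S$.
\end{enumerate}
\end{corollary}

\begin{proof}
\eqref{moduli1} is Theorem \ref{slopeI_thm}. In \eqref{moduli2}, Theorem
\ref{slopeII_thm} shows that the class is nonnegative on every curve that meets a
certain dense open subset of $S$. Such a class is pseudo-effective by
\cite[Theorem 0.2]{BDPP}.
\end{proof}

Suppose that $\sM_{n,v}$ has positive dimension. Consider the largest $x$ for which
$\lambda_m-x\lambda_{\CM}$ is nef, and the smallest $x$ for which
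$x\lambda_{\CM}-\lambda_m$ is nef. By \eqref{moduli1}, both equal
$m^{n+1}/(n+1)!+O(m^n)$, where the implied constant depends only on $n$.

The following examples show the limits of our results.

\begin{example}\label{m1_ex}
Theorem \ref{slopeII_thm} fails for $m=1$ and $n=2$. Fix a cubic polynomial $p$ with
distinct roots, and consider the curves $y^2=p(x^2+t)$ of genus two. They acquire a
node when $p(t)=0$. After a base change they form a non-isotrivial stable family
$h\colon\mathcal C\to B$. The involution $\iota(x,y)=(-x,-y)$ extends to
$\mathcal C$. The anti-invariant part of $h_*\omega_{\mathcal C/B}$ is spanned by
$x\,dx/y$, which comes from the fixed elliptic curve $y^2=p(u)$. So it is a trivial
line bundle.

Let $C$ be a fixed curve of genus two, with hyperelliptic involution $j$, and set
$X:=(\mathcal C\times C)/\langle(\iota,j)\rangle$. The quotient map is \'etale in
codimension one, so $X\to B$ is a stable family. Its general fiber has only
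ordinary double points. We have $\sE_1\simeq\sO_B^{\oplus 2}$, whereas
$K_f^3=3K_{\mathcal C/B}^2>0$. Products with further copies of $C$ give examples for
all $n\geqslant 2$.
\end{example}

\begin{example}\label{zero_ex}
Let $V$ be a canonical model of dimension $n-1$ with $H^0(V,mK_V)=0$. For the family
$\mathcal C\times V\to B$ we have $\sE_m=0$ and $K_f^{n+1}>0$. So the hypothesis
$\sE_m\neq 0$ is needed in Theorem \ref{slopeII_thm}, and any constant $a$ for which
Theorem \ref{slopeI_thm} holds satisfies $a\geqslant m-1$. By the examples of Esser,
Totaro and Wang \cite{ETW}, such $m$ can be doubly exponential in $n$.

Finally, for stable families of curves we have
$2\deg\sE_m=m(m-1)K_f^2+2\deg\sE_1$. Hence the relative error of order $1/m$ in
Theorem \ref{slopeI_thm} cannot be improved.
\end{example}

\begin{thebibliography}{BCHM}

\bibitem[AI]{AI}
F.~Ambro and A.~Ito, \emph{Successive minima of line bundles},
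Adv. Math. \textbf{365} (2020); arXiv:1901.09341.

\bibitem[BS]{BS}
M.~A.~Barja and L.~Stoppino, \emph{Stability conditions and positivity of invariants
of fibrations}, arXiv:1212.4769.

\bibitem[BCHM]{BCHM}
C.~Birkar, P.~Cascini, C.~Hacon and J.~M\textsuperscript{c}Kernan, \emph{Existence of
minimal models for varieties of log general type}, J. Amer. Math. Soc. \textbf{23}
(2010).

\bibitem[BC]{BC}
S.~Boucksom and H.~Chen, \emph{Okounkov bodies of filtered linear series},
Compos. Math. \textbf{147} (2011).

\bibitem[BDPP]{BDPP}
S.~Boucksom, J.-P.~Demailly, M.~P\u aun and T.~Peternell, \emph{The pseudo-effective
cone of a compact K\"ahler manifold and varieties of negative Kodaira dimension},
J. Algebraic Geom. \textbf{22} (2013).

\bibitem[CJ]{CJ}
M.~Chen and Z.~Jiang, \emph{A reduction of canonical stability index of 4 and 5
dimensional projective varieties with large volume}, Ann. Inst. Fourier \textbf{67}
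(2017).

\bibitem[CPT]{CPT}
G.~Codogni, Zs.~Patakfalvi and L.~Tasin, \emph{Effective positivity of Hodge bundles
and applications}, arXiv:2506.10515.

\bibitem[CTV]{CTV}
G.~Codogni, L.~Tasin and F.~Viviani, \emph{Slope inequalities for KSB-stable and
K-stable families}, Proc. Lond. Math. Soc. \textbf{126} (2023); arXiv:2107.09553.

\bibitem[CH]{CH}
M.~Cornalba and J.~Harris, \emph{Divisor classes associated to families of stable
varieties, with applications to the moduli space of curves},
Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{21} (1988).

\bibitem[EKL]{EKL}
L.~Ein, O.~K\"uchle and R.~Lazarsfeld, \emph{Local positivity of ample line bundles},
J. Differential Geom. \textbf{42} (1995).

\bibitem[ETW]{ETW}
L.~Esser, B.~Totaro and C.~Wang, \emph{Varieties of general type with doubly
exponential asymptotics}, Trans. Amer. Math. Soc. Ser. B \textbf{10} (2023).

\bibitem[F14]{F14}
O.~Fujino, \emph{Fundamental theorems for semi log canonical pairs},
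Algebr. Geom. \textbf{1} (2014); arXiv:1202.5365.

\bibitem[F18]{F18}
O.~Fujino, \emph{Semipositivity theorems for moduli problems},
Ann. of Math. \textbf{187} (2018).

\bibitem[Fu]{Fu}
W.~Fulton, \emph{Intersection theory}, second edition, Springer, 1998.

\bibitem[HMX]{HMX}
C.~Hacon, J.~M\textsuperscript{c}Kernan and C.~Xu, \emph{ACC for log canonical
thresholds}, Ann. of Math. \textbf{180} (2014).

\bibitem[He]{He}
D.~Hensley, \emph{Lattice vertex polytopes with interior lattice points},
Pacific J. Math. \textbf{105} (1983).

\bibitem[HK]{HK}
J.-M.~Hwang and J.~Keum, \emph{Seshadri-exceptional foliations},
Math. Ann. \textbf{325} (2003).

\bibitem[Ka]{Ka}
Y.~Kawamata, \emph{Kodaira dimension of algebraic fiber spaces over curves},
Invent. Math. \textbf{66} (1982).

\bibitem[K90]{K90}
J.~Koll\'ar, \emph{Projectivity of complete moduli},
J. Differential Geom. \textbf{32} (1990).

\bibitem[K23]{K23}
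J.~Koll\'ar, \emph{Families of varieties of general type},
Cambridge University Press, 2023.

\bibitem[L]{L}
R.~Lazarsfeld, \emph{Positivity in algebraic geometry I, II}, Springer, 2004.

\bibitem[LM]{LM}
R.~Lazarsfeld and M.~Musta\c t\u a, \emph{Convex bodies associated to linear series},
Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{42} (2009).

\bibitem[Na]{Na}
M.~Nakamaye, \emph{Seshadri constants and the geometry of surfaces},
J. Reine Angew. Math. \textbf{564} (2003).

\bibitem[O]{O}
K.~Ohno, \emph{Some inequalities for minimal fibrations of surfaces of general type
over curves}, J. Math. Soc. Japan \textbf{44} (1992).

\bibitem[PX]{PX}
Zs.~Patakfalvi and C.~Xu, \emph{Ampleness of the CM line bundle on the moduli space
of canonically polarized varieties}, Algebr. Geom. \textbf{4} (2017).

\bibitem[Pi]{Pi}
O.~Pikhurko, \emph{Lattice points in lattice polytopes},
Mathematika \textbf{48} (2001).

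\bibitem[V]{V}
E.~Viehweg, \emph{Quasi-projective moduli for polarized manifolds}, Springer, 1995.

\bibitem[X]{X}
G.~Xiao, \emph{Fibered algebraic surfaces with low slope},
Math. Ann. \textbf{276} (1987).

\bibitem[YZ]{YZ}
X.~Yuan and T.~Zhang, \emph{Effective bounds of linear series on algebraic varieties
and arithmetic varieties}, J. Reine Angew. Math. \textbf{736} (2018); arXiv:1401.5772.

\end{thebibliography}

\end{document}
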